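# Minimizers of the $L^2$ Norm of Curvature among Scalar-Flat Metrics on 3-Manifolds

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

This paper solves the existence problem for minimizers of the $L^2$ norm of curvature on closed oriented 3-manifolds, under the scalar curvature constraint studied by Anderson in [An2].

Let $M$ be a connected oriented 3-manifold. For a metric $g$ on $M$, write $r$, $s$ and $z$ for the Ricci, scalar and trace-free Ricci curvatures, $v$ for the volume, and
$$\mathcal R^2(g)=\int_M|r|^2\,dV .$$
For $M$ closed, set
$$I(M)=\inf\{\,v^{1/3}\mathcal R^2(g)\ :\ g\text{ smooth},\ s_g=0\,\}. \tag{0.1}$$
When $s=0$, all quadratic curvature functionals in dimension 3 are multiples of $\mathcal R^2$, so nothing depends on the choice of $r$. The Euler-Lagrange equations of (0.1) are
$$\nabla\mathcal R^2+L^*\omega+c\,g=0,\qquad \Delta\omega=-\tfrac14|r|^2+\tfrac32c, \tag{0.2}$$
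where $L^*\omega=D^2\omega-\Delta\omega\cdot g-\omega r$ and $c=\mathcal R^2/6v$. Apart from the constant $c$, these are the $\mathcal R^2_s$ equations of [An2].

A closed $M$ has a scalar-flat metric exactly when it admits a flat metric or a metric with $s>0$, [KW]. The manifolds of the second kind are the connected sums of spherical space forms and copies of $S^2\times S^1$, [SY], [GL], [Pe].

**Theorem 0.1.** *Let $M$ be a closed oriented 3-manifold admitting a scalar-flat metric.*

*(i) If $\pi_1(M)$ is not virtually abelian, then $I(M)>0$, and the infimum is realized by a smooth scalar-flat metric on $M$, which satisfies (0.2).*

*(ii) If $\pi_1(M)$ is virtually abelian, then $I(M)=0$. The infimum is then realized only by flat metrics.*

Thus every non-trivial connected sum as above, other than $\mathbb{RP}^3\#\mathbb{RP}^3$, carries an optimal scalar-flat metric. These are exactly the manifolds of positive scalar curvature which carry no Thurston geometry. For optimal metrics in dimension 4, see [L].

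All of these manifolds are graph manifolds. Without the constraint they collapse with bounded curvature [CG], and the infimum of $v^{1/3}\mathcal R^2$ is 0. Accordingly, the general existence theory of [An1] produces minimizers only on an open, possibly empty, manifold. Theorem 0.1 rests on the following inequality, which shows that the condition $s\ge0$ prevents all such degeneration. We write $|D|$ for volume and $|\partial D|$ for area.

**Theorem 0.2.** *There is an absolute constant $c_o>0$ with the following property. Let $(M,g)$ be a closed, oriented, non-flat 3-manifold with $s\ge0$, and suppose $M$ has a connected $d$-sheeted cover with $b_1\ge3$. Then every domain $D\subset M$ with $|D|\le v/2$ satisfies*
$$|\partial D|\ \ge\ \frac{c_o}{d^{3}\,\mathcal R^2(g)^{2}}\Big(\frac{|D|}{v}\Big)^{2/3}. \tag{0.3}$$

Such a cover exists whenever $\pi_1(M)$ is not virtually abelian. By Theorem 0.1(ii), no such inequality holds on the remaining manifolds of positive scalar curvature.

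The idea that a lower bound on $s$ should restrict collapse under integral curvature bounds is due to Reiris. He formulated conjectures in this direction in [Re1], and proved analogues for stable minimal surfaces in [Re2], where non-collapse propagates from a non-collapsed base point. Dong and Song [DS] prove non-collapse for asymptotically flat manifolds of small mass and small $L^2$ curvature. In Theorem 0.2 nothing is assumed small, and no point is assumed to be non-collapsed. The existence of such a point is deduced from the topology of $M$.

Next we consider the asymptotically flat form of the problem, described in [An2, §1], in which the mass replaces the volume. The Schwarzschild metric on $\mathbb R\times S^2$ is shown to be a critical point in [An2, Prop. 5.1]. It is in fact the unique absolute minimizer. Asymptotic flatness is meant in the sense of [HI].

**Theorem 0.3.** *Let $(N,g)$ be a complete, oriented, asymptotically flat 3-manifold with $s\ge0$, not diffeomorphic to $\mathbb R^3$. Suppose $N$ has $k$ ends, of finite masses $m_1,\dots,m_k$. Then*
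$$(m_1+\dots+m_k)\,\mathcal R^2(g)\ \ge\ \frac{16\pi}{5}\,k^2 . \tag{0.4}$$
*Equality holds exactly for the Schwarzschild metric, ($k=2$), and its quotient on $\mathbb{RP}^3\setminus\{pt\}$, ($k=1$).*

The proof uses the inverse mean curvature flow of Huisken and Ilmanen [HI]. Its use to separate the trivial topology from all others follows Bray and Neves [BN].

Several questions remain open. We do not know if the minimizers in Theorem 0.1 are unique, or if the constant in (0.3) can be made independent of $d$. We also do not settle the structure of the *unconstrained* minimizers, cf. [An2, Remark 5.5].

In §1 we show that a minimizing boundary in a collapsed region has no spherical component. This is used in §2 to find one non-collapsed point, and again in §3 to prove Theorem 0.2. Theorem 0.1 is proved in §4, and Theorem 0.3 in §5, which is independent of the other sections.

## 1. Flat Limits and Minimizing Boundaries.

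On a closed 3-manifold, define the volume radius by
$$\nu(x)=\sup\{t:\ |B_x(t')|\ge (t')^3\ \text{ for all }t'\le t\}.$$
Then $0<\nu(x)<\infty$ and $|B_x(\nu(x))|=\nu(x)^3$. The product $\nu(x)\,\mathcal R^2(g)$ is scale-invariant. Fix $\alpha\in(0,\frac12)$. The following is standard.

**Lemma 1.1.** *Let $(M_i,g_i,x_i)$ be closed 3-manifolds with $\mathcal R^2(g_i)\to0$ and $|B_{x_i}(1)|\ge1$. Then a subsequence converges in the pointed $C^\alpha$ topology to a complete flat 3-manifold $(X,x)$.*

**Proof:** The volume comparison theorem of Petersen and Wei [PW], with exponent $2>\frac32$, gives
$$\big(R^{-3}|B_y(R)|\big)^{1/4}-\big(t^{-3}|B_y(t)|\big)^{1/4}\le C(R)\,\|r\|_{L^2}^{1/2},\qquad t<R .$$
If $y\in B_{x_i}(R-1)$, then $B_y(R)\supset B_{x_i}(1)$. Hence $|B_y(t)|\ge c(R)t^3$ for all such $y$ and all $t\le 1$, once $i$ is large.

In dimension 3, $r$ determines the full curvature. The $L^{2,2}$ harmonic radius is therefore bounded below at bounded distance from $x_i$, and a subsequence converges weakly in $L^{2,2}$ and strongly in $C^\alpha$, cf. [An1, §3], [Pt]. The limit has $r=0$, and so is smooth and flat. ∎

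In particular, suppose that
$$\nu(x_i)\,\mathcal R^2(g_i)\to0. \tag{1.1}$$
Then $(M_i,\nu(x_i)^{-2}g_i,x_i)$ subconverges to a flat $(X,x)$ with $|B_x(1)|=1<4\pi/3$. Thus $X$ contains a non-contractible loop at $x$ of length at most 2. This loop has infinite order, since $\pi_1(X)$ is torsion-free.

Now let $(N_i,x_i)$ be any sequence of smooth complete 3-manifolds converging in $C^\alpha$ to a flat $(X,x)$. Let $D_i\subset N_i$ be open sets with smooth boundary, with $x_i\in\partial D_i$. Call $\{D_i\}$ *asymptotically minimizing* if there are numbers $\mu_i\to0$ such that, for each $R$ and all large $i$,
$$|\partial D_i\cap B_{x_i}(R)|\le|\partial D'\cap B_{x_i}(R)|+\mu_i|D_i\triangle D'| \tag{1.2}$$
whenever $D_i\triangle D'\Subset B_{x_i}(R)$.

We use the compactness and regularity theory for such sets; see [Mg, Part III], and [Si] for Hölder continuous metrics. A subsequence converges to a locally perimeter minimizing set $D\subset X$. Its boundary is smooth and contains $x$, and $\partial D_i\to\partial D$ locally as $C^1$ graphs, with multiplicity one.

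**Lemma 1.2.** *Let $\Sigma_i$ be a compact component of $\partial D_i\subset N_i$. Suppose that, along any subsequence and for any points $x_i\in\Sigma_i$, one may rescale the metrics and pass to a further subsequence so that*

*(a) $(N_i,x_i)$ converges in $C^\alpha$ to a complete flat manifold $X$ with $\pi_1(X)\neq1$, and*

*(b) $\{D_i\}$ is asymptotically minimizing.*

*Then $\Sigma_i$ is not a sphere for large $i$.*

**Proof:** Suppose all $\Sigma_i$ are spheres. Take a limit $D\subset X$ as above, and let $S$ be the component of $\partial D$ through $x$. It is a complete two-sided stable minimal surface in a flat manifold, and so is totally geodesic, [FS].

Comparison with $D\setminus B_x(t)$ gives $|\partial D\cap B_x(t)|\le|\partial B_x(t)|$ for almost every $t$. By (a), $X$ has at most quadratic volume growth. Integrating over $t\in[R,2R]$ gives
$$|S\cap B_x(R)|\le R^{-1}|B_x(2R)|\le CR .$$
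Hence $S$ is not a plane. Its compact subsets embed in spheres, so $S$ is a flat cylinder.

Since the points $x_i$ were arbitrary, the following holds on $\Sigma=\Sigma_i$ for a fixed large $i$. Every $x\in\Sigma$ lies on the middle circle $c_x$ of a *neck*. This is an embedded flat cylinder, of some circumference $\ell(x)$ and of length $200\ell(x)$, whose embedding distorts lengths by at most 1%. The numbers $\ell(x)$ are bounded below by some $\ell_o>0$, since a sufficiently short $c_x$ would contract in a geodesic disc inside its neck.

Let $a(x)$ be the smaller of the areas of the two discs bounded by $c_x$. Choose $x$ with $a(x)<\inf a+\ell_o^2$. Let $y$ lie in the neck of $x$, at height $50\ell(x)$ on the side of the smaller disc.

If $\ell(y)>10\ell(x)$, then the parallel circle through $y$ in the neck of $x$ lies in a disc of radius $\ell(x)$ about $y$ in the neck of $y$. This disc is contained in the neck of $x$, where the circle is essential, a contradiction. Hence $\ell(y)\le10\ell(x)$, and $c_y$ lies in the neck of $x$, above height $40\ell(x)$. It then bounds a disc of area at most $a(x)-30\ell(x)^2$, contradicting the choice of $x$. ∎

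## 2. Non-Existence of Total Collapse.

The purpose of this section is to prove the following result.

**Proposition 2.1.** *There is an absolute constant $a_o>0$ such that every closed oriented $(M,g)$ with $s>0$ and $b_1(M)\ge3$ has a point $x_o$ with $\nu(x_o)\,\mathcal R^2(g)\ge a_o$.*

The proof is by contradiction. Assume throughout this section that $(M_i,g_i)$ satisfy the hypotheses, and that
$$\sup_{M_i}\nu\cdot\mathcal R^2(g_i)\to0 . \tag{2.1}$$
The index $i$ is usually omitted.

An area minimizing sphere in $M$ does not by itself contradict Lemma 1.2. It may cut across the short loops, and so fail to be a boundary even locally. This happens in a collapsed $S^2\times S^1$. We therefore construct, in a cover of bounded degree, a homology class which has zero intersection with all short loops.

We use the structure theorem of Cheeger, Fukaya and Gromov in the following form, [CFG, Thms. 1.3, 1.7 and Appendix 1]. There are constants $\varepsilon_o>0$ and $k_o$ such that any closed 3-manifold with sectional curvature in $[-1,1]$ carries an N-structure with compact orbits, with this local description. Each ball $B_x(\varepsilon_o)$ lies in a saturated tubular neighborhood $U\subset B_x(1)$ of an orbit, and the fundamental group of each orbit in $U$ has image of index at most $k_o$ in $\pi_1(U)$. A set is *saturated* if it is a union of orbits.

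**Lemma 2.2.** *For large $i$, $M$ carries an N-structure whose orbits all have positive dimension. If $\gamma$ is a loop at any $x\in M$ of length at most $3\nu(x)$, then $\gamma^{k_o!}$ is freely homotopic to a loop in an orbit.*

**Proof:** For every $\eta>0$ there is a constant $C(\eta)$ such that, for large $i$ and all $x,y$,
$$\nu(y)\le C(\eta)\,\nu(x)+\eta\,\mathrm{dist}(x,y). \tag{2.2}$$
Otherwise there are points with $\nu(x_i)/\nu(y_i)\to0$ and $\mathrm{dist}(x_i,y_i)\le\nu(y_i)/\eta$. Rescale so that $\nu(y_i)=1$. By (2.1) and Lemma 1.1, the $x_i$ subconverge to a point of a flat limit. Then $\nu(x_i)$ is bounded below, a contradiction.

Fix a large $\lambda$. The function $\sup_y\big(\lambda\nu(y)-\frac1{10}\mathrm{dist}(x,y)\big)$ is $\frac1{10}$-Lipschitz in $x$. Smoothing it and using (2.2), we obtain a smooth function $\rho$ with
$$\lambda\nu\le\rho\le C(\lambda)\nu,\qquad|\nabla\rho|\le\tfrac15 .$$
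Put $g'=\rho^{-2}g$.

For large $i$, every ball $B_x(3\rho(x))$, rescaled by $\rho(x)$, is as close as desired in $C^\alpha$ to a ball in a flat manifold $X$. Composing with the covering $\mathbb R^3\to X$ gives a local diffeomorphism from the Euclidean ball of radius 2 into $M$, centered at $x$. The pullback of $g'$ is uniformly positive and bounded in $C^\alpha$, with constants *independent of $\lambda$*. By Schauder theory, the same holds in harmonic coordinates on a smaller ball of definite size.

This is the hypothesis of the smoothing theorem of Petersen, Wei and Ye [PWY, Thm. 1.1]. It gives a metric $g''$, uniformly equivalent to $g'$ and of bounded curvature, again with constants independent of $\lambda$. After multiplying $g''$ by a fixed constant, its curvature lies in $[-1,1]$, and its unit ball about $x$ lies in the $g$-ball $B_x(\rho(x))$.

Apply the structure theorem to $g''$. A loop at $x$ of $g$-length at most $3\nu(x)$ has $g''$-length at most $C/\lambda$. Choose $\lambda$ so that this is less than $\varepsilon_o$. The loop then lies in $U$, which gives the second assertion.

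Finally, $U$ is identified with a subset of $X$. By the remark following (1.1), $\pi_1(U)$ is infinite. Hence no orbit in $U$ is a point. ∎

Since $s>0$, $M$ is not an infranilmanifold, so the orbits are circles, tori or Klein bottles. The N-structure thus gives $M$ the usual graph manifold structure, cf. [CG], [An1, §2]. A finite family of disjoint saturated tori cuts $M$ into pieces of two kinds. Those of the first kind are Seifert fibered, the fibers being the orbits outside a collar of the boundary. Those of the second kind are solid tori, products $T^2\times I$, or twisted $I$-bundles over the Klein bottle.

Let $G=(\mathbb Z_3)^3$. Since $b_1(M)\ge3$, there is a connected regular cover $\widehat M\to M$ with group $G$. Lift the orbits, tori and pieces to $\widehat M$.

**Lemma 2.3.** *The manifold $\widehat M$ contains a non-separating saturated torus $T$.*

**Proof:** We may assume that all the lifted tori separate. The dual graph of the decomposition is then a finite tree. Since $G$ has odd order, it fixes a vertex, and so preserves a piece $\widehat P$. The fundamental group of $\widehat P/G$ maps onto $G$, and hence is not generated by two elements. Thus $\widehat P$ is of the first kind.

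The group $G$ acts on the base surface $F$ of $\widehat P$. The kernel of this action acts freely on a fiber, and so is cyclic. Hence $(\mathbb Z_3)^2$ acts faithfully on $F$, and on the closed surface obtained by capping off $\partial F$. A group of odd order acting faithfully on $S^2$ or $\mathbb{RP}^2$ is cyclic, so this closed surface is neither of these.

It follows that $F$ contains a two-sided non-separating simple closed curve. It may be chosen to avoid the cone points and the boundary collar. The union of the fibers over it is the required torus. ∎

**Proof of Proposition 2.1.** Let $\beta\in H^1(\widehat M;\mathbb Z)$ be the primitive class dual to $T$, and let $\widetilde M\to\widehat M$ be the corresponding infinite cyclic cover. An orbit is either disjoint from $T$ or contained in it, so $\beta$ vanishes on all loops in orbits. The group $G$ has exponent 3. Hence Lemma 2.2 gives, with $q=3\cdot k_o!$,
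$$\text{if $\gamma$ is a loop at $x\in M$ of length $\le3\nu(x)$, then all lifts of $\gamma^q$ to $\widetilde M$ are closed.} \tag{2.3}$$

Minimize mass among integral cycles in $\widehat M$ homologous to $T$. The minimizer is a sum, with multiplicities, of smooth embedded two-sided stable minimal surfaces. Since $s>0$, these are spheres, [SY].

In codimension one, the minimizer also minimizes among real cycles, [F]. Its lift to $\widetilde M$ is therefore minimizing under compactly supported changes. Indeed, a better competitor could be placed in a large finite cyclic cover of $\widehat M$, pushed forward, and divided by the degree.

The lift is the boundary of an integer-valued function $u$ on $\widetilde M$. By the co-area formula, $D=\{u\ge1\}$ is locally perimeter minimizing. Let $\Sigma$ be a component of $\partial D$. It is a sphere.

We check the hypotheses of Lemma 1.2. Condition (b) holds with $\mu_i=0$. Let $\tilde x_i\in\Sigma_i$ lie over $x_i\in M_i$, and rescale so that $\nu(x_i)=1$. By (2.1), a subsequence of $(M_i,x_i)$ converges to a flat $X$, which contains a loop $\gamma$ at $x$ of infinite order and of length at most 2. The covers $(\widetilde M_i,\tilde x_i)$ then subconverge in $C^\alpha$ to a covering $X'$ of $X$. By (2.3), $\gamma^q$ lifts to a closed loop in $X'$, so that $\pi_1(X')\ne1$. This is (a), and Lemma 1.2 gives a contradiction. ∎

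## 3. The Isoperimetric Inequality.

In this section we prove Theorem 0.2. The second variation of isoperimetric surfaces is used much as in [Br].

**Proof of Theorem 0.2.** On a $d$-sheeted cover, $|\partial D|$ and $\mathcal R^2$ are multiplied by $d$, while $|D|/v$ is unchanged. We may thus assume $d=1$. Since $g$ is not flat, the Ricci flow approximates it smoothly by metrics with $s>0$, so we may also assume $s>0$. Scale $g$ so that $\mathcal R^2(g)=1$.

By Proposition 2.1, there is a point $x_o$ with $\nu(x_o)\ge a_o$. We claim that $x_o$ has a neighborhood $B$ which is 2-bi-Lipschitz to a Euclidean ball of an absolute radius $t_o>0$. If this failed for radii $t_i\to0$, we could rescale by $t_i$ and apply Lemma 1.1. The volume radius would tend to infinity, so the flat limit would be $\mathbb R^3$, a contradiction.

By the relative isoperimetric inequality in $B$, there is an absolute $\varepsilon_1>0$ such that
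$$|\partial D|\le\varepsilon_1\ \text{ and }\ |D\cap B|\le\tfrac12|B|\quad\Longrightarrow\quad|D\cap B|\le\tfrac14|B| . \tag{3.1}$$
Define
$$\iota=\inf\big\{\,|\partial D|\,/\,|D|^{2/3}\ :\ |D|>0,\ \ |D\cap B|\le\tfrac12|B|\,\big\}. \tag{3.2}$$
If $0<|D|\le v/2$, then $D$ or its complement is admissible in (3.2). In both cases $|\partial D|\ge\iota|D|^{2/3}$. It therefore suffices to bound $\iota\,v^{2/3}$ below by an absolute constant.

Suppose instead that $\iota\,v^{2/3}\to0$ along a sequence $(M_i,g_i)$. Since $v\ge|B|$, also $\iota\to0$. On a fixed closed manifold, sets of small volume satisfy almost the Euclidean isoperimetric inequality. Hence for large $i$ a minimizing sequence in (3.2) has volume bounded away from 0, and the infimum is realized by a set $D=D_i$ of finite perimeter.

Write $A=|\partial D|$, $V=|D|$ and $\mu=A/V$. Then
$$A\le\iota\,v^{2/3}\to0,\qquad\mu^2A=\iota^3\to0 . \tag{3.3}$$
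By (3.1), the constraint in (3.2) is satisfied by every $D'$ with $|D\triangle D'|\le\frac14|B|$. For such $D'$, minimality gives
$$|\partial D'|\ \ge\ A\,(|D'|/V)^{2/3}\ \ge\ A-\mu\,|D\triangle D'| . \tag{3.4}$$
In particular, $\partial D$ is a non-empty smooth surface, of constant mean curvature $H=\frac23A/V$.

**Step 1. Some component of $\partial D$ is a sphere.** Move $\partial D$ at unit speed along its outward normal $n$, and let $II$ be its second fundamental form. Then
$$(\log A)''=-\frac1A\int_{\partial D}\big(|II|^2+r(n,n)\big),\qquad(\log V)''=\frac{HA}{V}-\frac{A^2}{V^2}=-\tfrac34H^2 .$$
Since $\log A-\frac23\log V$ has a local minimum,
$$\int_{\partial D}\big(|II|^2+r(n,n)\big)\le\tfrac12H^2A .$$
If $K$ is the Gauss curvature of $\partial D$, the Gauss equation gives
$$|II|^2+r(n,n)=\tfrac12(s+H^2+|II|^2)-K\ \ge\ \tfrac34H^2-K .$$
Hence $2\pi\chi(\partial D)\ge\frac14H^2A>0$.

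**Step 2. For any points $x_i\in\partial D_i$, the ratio $\nu(x_i)/\sqrt{A_i}$ is bounded.** If not, then by (3.3) we may choose $t_i\le\nu(x_i)$, along a subsequence, with
$$t_i/\sqrt{A_i}\to\infty,\qquad t_i\to0,\qquad t_i\mu_i\to0 .$$
By Lemma 1.1, $(M_i,t_i^{-2}g_i,x_i)$ subconverges to a flat manifold. In particular $|B_{x_i}(Rt_i)|\to0$ for each $R$, so (3.4) applies to all changes of $D_i$ within these balls. Thus $\{D_i\}$ is asymptotically minimizing in the rescaled metrics, and $\partial D_i$ converges to a smooth surface through the base point. This is impossible, since $A_i/t_i^2\to0$.

**Step 3.** By Step 2 and (3.3), any points $x_i\in\partial D_i$ satisfy $\nu(x_i)\to0$ and $\nu(x_i)\mu_i\to0$. Rescale so that $\nu(x_i)=1$. Condition (a) of Lemma 1.2 holds by (1.1), and (b) holds as in Step 2. Lemma 1.2 now contradicts Step 1. ∎

**Corollary 3.1.** *Let $M$ be closed and oriented, with $\pi_1(M)$ not virtually abelian, and let $\Lambda<\infty$. Then the set of smooth metrics on $M$ with*
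$$s\ge0,\qquad v=1,\qquad\mathcal R^2\le\Lambda$$
*is precompact in the weak $L^{2,2}$ topology, modulo diffeomorphisms.*

**Proof:** Suppose the set is non-empty. Then $M$ admits $s>0$, so $\pi_1(M)$ is a free product of finite and infinite cyclic groups. It is therefore virtually free. As it is not virtually abelian, it has a free subgroup of finite index and of rank at least 3.

Theorem 0.2 now gives a uniform isoperimetric inequality. Applied to geodesic balls, this gives $|B_x(t)|\ge\min(ct^3,\frac12)$ for all $x$ and $t$, with $c=c(M,\Lambda)>0$, and hence also a diameter bound. The result follows from the $L^{2,2}$ compactness theorem, [An1, §3], [Pt]. ∎

## 4. Existence and Regularity of Minimizers.

In dimension 3, $L^{2,2}$ embeds in $C^{1/2}$ and in $L^{1,6}$. Hence $r$ and $s$ are smooth maps from the space of $L^{2,2}$ metrics on $M$ to $L^2$. They are also continuous under weak convergence of metrics, since this implies strong convergence in $C^0$ and $L^{1,4}$.

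**Lemma 4.1.** *Let $g$ be an $L^{2,2}$ metric on a closed $M$, with $s=0$ and $r\not\equiv0$. Then the derivative $s':L^{2,2}\to L^2$ at $g$ is surjective, and $g$ is a strong $L^{2,2}$ limit of smooth scalar-flat metrics.*

**Proof:** Choose a smooth symmetric form $h$ with $\int s'(h)=-\int\langle r,h\rangle\ne0$. For $g'$ near $g$, $t$ near 0, and $u\in L^{2,2}$ with $\int(u-1)\,dV_g=0$, put
$$\Phi(g',t,u)=-8\Delta_{g'+th}\,u+s_{g'+th}\,u\ \in L^2 .$$
The derivative in $(t,u)$ at $(g,0,1)$ is
$$(\dot t,\dot u)\mapsto\dot t\,s'(h)-8\Delta\dot u=s'(\dot t\,h+4\dot u\,g).$$
This is an isomorphism, since the range of $\Delta$ consists of the functions of mean zero. In particular $s'$ is surjective.

By the implicit function theorem, $\Phi=0$ has a solution $(t,u)$ which tends to $(0,1)$ as $g'\to g$. If $g'$ is smooth, then $u$ is smooth and positive, and $u^4(g'+th)$ is a smooth scalar-flat metric close to $g$. ∎

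**Proof of Theorem 0.1(i).** Take a minimizing sequence of unit volume. By Corollary 3.1, after applying diffeomorphisms a subsequence converges weakly to an $L^{2,2}$ metric $g$ on $M$, with $s=0$, $v=1$ and $\mathcal R^2(g)\le I(M)$.

No $L^{2,2}$ metric on $M$ has $r\equiv0$, since it would be flat and $\pi_1(M)$ would be virtually abelian. Hence $I(M)>0$. By Lemma 4.1, $\mathcal R^2(g)=I(M)$, and $g$ minimizes $v^{1/3}\mathcal R^2$ among all scalar-flat $L^{2,2}$ metrics.

Since $s'$ is surjective, there is a Lagrange multiplier $\omega\in L^2$ for which (0.2) holds weakly. By the Bianchi identity, $r$ is weakly divergence-free. The equations therefore read
$$\int\omega\,\Delta\phi=\int\big(\tfrac32c-\tfrac14|r|^2\big)\phi, \tag{4.1}$$
$$\int\langle r,D^*Dh\rangle+\omega\,(\delta\delta h-\Delta\,\mathrm{tr}\,h)+\langle Q,h\rangle=0, \tag{4.2}$$
for all functions $\phi$ and symmetric forms $h$ in $L^{2,2}$. Here $Q$ is the sum of $cg-\omega r$ and terms quadratic in $r$.

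It remains to prove smoothness. When $c=0$ this is [An2, Thm. 3.1]; we give a short version of the argument which allows for $c$. For $\frac32<q\le2$, the operator $P=1+D^*D$ is an isomorphism $L^{2,q}\to L^q$, on functions and on symmetric forms. Indeed, its leading coefficients are continuous, its lower order terms are compact, and it is injective.

*First step.* For such $q$ we have $L^{2,q}\subset L^\infty$. Since $|r|^2\in L^1$, (4.1) gives $|\int\omega\,P\phi|\le C\|P\phi\|_{L^q}$. By duality, $\omega\in L^p$ for all $p<3$. Then (4.2) gives $|\int\langle r,Ph\rangle|\le C\|Ph\|_{L^q}$, so that $r\in L^p$ for all $p<3$.

*Second step.* Now $|r|^2$ and $Q$ lie in $L^{6/5}$, and so define bounded functionals on $L^{1,2}$. An $L^2$ solution of an equation for $P$ in the above weak sense is unique, because $P$ maps $L^{2,2}$ onto $L^2$. Hence (4.1) gives $\omega\in L^{1,2}$, and then (4.2) gives $r\in L^{1,2}$.

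*Third step.* Now $\omega,r\in L^6$, so $|r|^2$ and $Q$ lie in $L^2$. As before, $\omega\in L^{2,2}$, and then $r\in L^{2,2}\subset C^{1/2}$.

Thus $g\in C^{2,1/2}$ in harmonic coordinates. Schauder estimates, applied in turn to $\omega$, $r$ and $g$, show that $g$ and $\omega$ are smooth in the harmonic atlas. This atlas is $C^1$ compatible with the given one, and so defines a manifold diffeomorphic to $M$. ∎

**Proof of Theorem 0.1(ii).** If $M$ admits a flat metric there is nothing to prove. Otherwise $M$ is a spherical space form, $S^2\times S^1$, or $\mathbb{RP}^3\#\mathbb{RP}^3$. Each of these is Seifert fibered over a 2-orbifold $(F,g_F)$ of Gauss curvature $K>0$.

Let $\theta$ be a connection form, defined locally up to sign, and let $\phi$ be a non-constant smooth function on $F$. Consider
$$g_{\varepsilon,t}=g_F+\varepsilon^2f^2\theta^2,\qquad f=e^{t\phi}.$$
For bounded $t$, the curvature stays bounded as $\varepsilon\to0$, and $s=2K-2f^{-1}\Delta_Ff+O(\varepsilon^2)$.

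The lowest eigenfunction $u$ of $-8\Delta+s$ is constant on the fibers. Writing $u=wf^{-1/2}$, the associated quadratic form is a positive multiple of
$$\int_F8|\nabla w|^2+\big(2K+2t\,\Delta_F\phi+O(\varepsilon^2)\big)w^2 .$$
Since $\Delta_F\phi$ is negative somewhere, there is a fixed $t_1$ such that, for all small $\varepsilon$, the lowest eigenvalue is positive at $t=0$ and negative at $t=t_1$. It thus vanishes at some $t_\varepsilon\in(0,t_1)$.

Normalize the corresponding eigenfunction by $\max u_\varepsilon=1$. By elliptic estimates on $F$, $\log u_\varepsilon$ is bounded in $C^2$, uniformly in $\varepsilon$. The metrics $u_\varepsilon^4\,g_{\varepsilon,t_\varepsilon}$ are scalar-flat, with bounded curvature and volume $O(\varepsilon)$. Hence $I(M)=0$. ∎

## 5. The Minimizing Property of the Schwarzschild Metric.

An *exterior region* is a complete connected asymptotically flat 3-manifold $E$ with one end, whose boundary is compact and minimal, and which contains no other compact minimal surface. The model is one half of the Schwarzschild manifold of mass $m$. If $\varrho$ is the area radius, then $|r|^2=|z|^2=6m^2\varrho^{-6}$ on the model, so that
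$$\int_E|z|^2=24\pi m^2\int_{2m}^\infty\varrho^{-4}\Big(1-\frac{2m}{\varrho}\Big)^{-1/2}d\varrho=\frac{16\pi}{5m}. \tag{5.1}$$

**Proposition 5.1.** *Let $E$ be an exterior region of mass $m$, with $s\ge0$ and $\partial E\neq\emptyset$. Then $m\int_E|z|^2\ge16\pi/5$, with equality only for the Schwarzschild exterior.*

**Proof:** Let $\Sigma_0$ be a component of $\partial E$. Let $\Sigma_t$, $t\ge0$, be the weak inverse mean curvature flow from $\Sigma_0$, which jumps over the other boundary components as in [HI, §6]. Put
$$A=|\Sigma_t|,\qquad w=\frac1{16\pi}\int_{\Sigma_t}H^2,\qquad\sigma=\int_{\Sigma_t}s,\qquad\tau=\int_{\Sigma_t}\big(|II|^2-\tfrac12H^2\big).$$
We use the following facts from [HI, §§4-7].

(1) The $\Sigma_t$ are connected. One has $A=e^t|\Sigma_0|$ for small $t$, and $A\to\infty$.

(2) For almost every $t$, $H>0$ almost everywhere on $\Sigma_t$, and the Gauss-Bonnet formula holds. The co-area formula gives $\int_E|z|^2\ge\int_0^\infty\int_{\Sigma_t}|z|^2H^{-1}\,dt$.

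(3) The growth formula holds, also across jumps:
$$16\pi\big(w(t_2)-w(t_1)\big)\le\int_{t_1}^{t_2}\psi\,dt,\qquad\psi=4\pi\chi(\Sigma_t)-8\pi w-\sigma-\tau . \tag{5.2}$$

(4) The Hawking mass $m_H=(A/16\pi)^{1/2}(1-w)$ is non-decreasing, and $0<m_H\le m$.

Thus $w(0)=0$, $w<1$, and $w\to1$ as $t\to\infty$. The surfaces $\Sigma_t$ need not all be spheres. However, $w$ can increase only when they are, and we estimate the curvature only at such times.

Suppose then that $\psi(t)>0$, and put $b=4\pi(1-w)$. By (5.2), $\chi(\Sigma_t)=2$ and $\psi\le2b-\sigma$. The ambient sectional curvature of $T\Sigma_t$ is $\frac s6-z(n,n)$. The Gauss equation and the Gauss-Bonnet formula give
$$-\int_{\Sigma_t}z(n,n)=b+\frac\tau2-\frac\sigma6\ \ge\ b-\frac\sigma6>0 .$$
Since $\sigma\ge0$, we have $(b-\frac\sigma6)^2\ge b(b-\frac\sigma3)\ge\frac12b\psi$. Using $|z|^2\ge\frac32z(n,n)^2$ and the Cauchy-Schwarz inequality,
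$$\int_{\Sigma_t}\frac{|z|^2}{H}\ \ge\ \frac32\,\frac{\big(\int z(n,n)\big)^2}{\int H}\ \ge\ \frac34\,\frac{b\,\psi}{(16\pi wA)^{1/2}}\ =\ \frac{3\pi}{m_H}\,\frac{(1-w)^2}{w^{1/2}}\,\frac{\psi}{16\pi}. \tag{5.3}$$

Let $\psi^+=\max(\psi,0)$. By (5.2), $w$ has locally bounded variation, and $16\pi\,dw\le\psi^+dt$ as measures. Apply the chain rule to primitives of bounded truncations of $(1-w)^2w^{-1/2}$. This gives
$$\int_0^\infty\frac{(1-w)^2}{w^{1/2}}\,\frac{\psi^+}{16\pi}\,dt\ \ge\ \int_0^1\frac{(1-w)^2}{w^{1/2}}\,dw=\frac{16}{15}. \tag{5.4}$$
The inequality follows from (2), (4), (5.3) and (5.4).

If equality holds, then $m_H=m$ at almost every time at which $\psi>0$. Such times accumulate at 0, since $w(0)=0$ and $w>0$ almost everywhere. By (1), it follows that $m\le(|\Sigma_0|/16\pi)^{1/2}$. This is the case of equality in the Riemannian Penrose inequality, so $E$ is the Schwarzschild exterior, [HI, Main Theorem]. ∎

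**Proof of Theorem 0.3.** By [HI, Lemma 4.1], each end of $N$ determines an exterior region $E_j$, diffeomorphic to $\mathbb R^3$ with finitely many balls removed. The interiors of the $E_j$ are disjoint open subsets of $N$. Each $\partial E_j$ is non-empty, since $N$ is not diffeomorphic to $\mathbb R^3$. As $|r|^2\ge|z|^2$, Proposition 5.1 gives
$$\mathcal R^2(g)\ \ge\ \frac{16\pi}{5}\sum_j\frac1{m_j}\ \ge\ \frac{16\pi}{5}\,\frac{k^2}{\sum_jm_j}.$$

Suppose equality holds. Then the $E_j$ are Schwarzschild exteriors of equal mass, and $r=0$ outside the union of their closures. Since $r$ does not vanish on a Schwarzschild horizon, this union is both open and closed, and so is all of $N$.

The round sphere $\partial E_1$ is therefore identified isometrically either with another $\partial E_j$, or with itself by the antipodal map. These give the two metrics in the statement, and both realize equality by (5.1). ∎
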